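# Conformally invariant spectral curves of surfaces of higher genus in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a conformally invariant spectral curve to every closed oriented surface of genus $g\ge2$ immersed in $\mathbb R^3$. The curve lies in the moduli space of flat connections of rank two. It has handles at infinity, and their position gives the Willmore functional. For $g\ge3$, and for $g=2$ if the non-umbilic set is connected, the curve determines the conformal structure and, up to a constant phase, the Hopf differential. It therefore determines the immersion up to conformal transformations, unless the surface is isothermic or constrained Willmore. This answers the question of Grinevich and Schmidt on a conformally invariant Bloch theory in higher genus.

## 1. Introduction

Let $X:M\to\mathbb R^3$ be a smooth immersion of a closed connected oriented surface of genus $g$. Its best known conformal invariant is the Willmore functional
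$$T=\int_M H^2\,dS .$$

For tori, $T$ is a small part of a much richer invariant. The Weierstrass representation attaches to a torus a doubly periodic Dirac operator. The multipliers of its Bloch solutions form a curve in $(\mathbb C^*)^2$, and $T$ is the first coefficient in the expansion of this curve at infinity (see [Ta]). Grinevich and Schmidt [GS] proved that the whole curve is conformally invariant, which settled a conjecture of Taimanov. They asked for an extension to $g\ge2$. The obstacle they named was the absence of a Bloch theory for Dirac operators on the hyperbolic plane, where the group of periods is not commutative.

The theory for tori was developed further in [Sc], [BLPP] and [BoPP]. In higher genus, spectral curves have been constructed for special surfaces, notably symmetric surfaces of constant mean curvature [HHS]. These constructions use the associated family of flat connections [Hi], [He1], which a general surface does not have. Bloch theories for Fuchsian groups have been studied in [MR], [NR], without reference to immersions. To our knowledge no conformally invariant spectral curve was known for a general surface of genus $g\ge2$.

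In this paper we construct one. We allow matrix multipliers of size $r$, and obtain conformally invariant Bloch varieties $\Gamma_r(X)$ of expected dimension
$$2r(r-2)(g-1)+1 .$$
This number is $1$ for tori. It is also $1$ in every genus when $r=2$. We prove the following for $g\ge2$.

1. The varieties $\Gamma_r(X)$ are analytic and conformally invariant, and $\Gamma_1(X)$ is finite (Theorem 1).
2. The one-dimensional part $\Sigma(X)$ of $\Gamma_2(X)$ is never empty. It has infinitely many handles, which are asymptotic to explicit conics. The centres of these conics give $T$ (Theorem 2).
3. The curve $\Sigma(X)$ determines the conformal structure, the spin structure and the Hopf differential up to a constant phase (Theorem 3). Hence it is a complete conformal invariant outside the classes of isothermic and constrained Willmore surfaces (Corollary 1). In genus two we assume here that the non-umbilic set is connected.

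For a surface of constant mean curvature, $\Gamma_2(X)$ contains the associated family (Example 1).

The idea is as follows. Twisting by a large flat line bundle makes the potential oscillate, so that it becomes a small perturbation. The unperturbed Bloch variety of rank two has two branches, given by the holomorphic and the antiholomorphic projective structures. They cross transversally at the Fuchsian uniformization of $M$. The perturbation resolves this crossing into a curve, and the method of stationary phase reads the Hopf differential off that curve.

**Remark 1.** Several ingredients are known. The operator (5) below is the quaternionic holomorphic structure on the bundle $V/L$ of [BLPP], where multipliers in $\mathbb H^*$ are considered. The short proof of conformal invariance is in the spirit of Pinkall's quaternionic argument reported in [GS]. The opening of double points into handles is modelled on the periodic theory [Kr], [Sc], [BoPP]. Recovering a potential by stationary phase at the critical points of a holomorphic phase goes back to Bukhgeim [Bu], and on Riemann surfaces to Guillarmou and Tzou [GT]. To recover the conformal structure we use a theorem of Baba [Ba].

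**Remark 2.** We do not know whether $\Gamma_2(X)$ can have components of dimension greater than one. No result below depends on this.

## 2. Generalized Weierstrass construction

We identify $\mathbb R^3$ with the traceless Hermitian $2\times2$ matrices, so that $X^2=|X|^2$. The immersion makes $M$ a Riemann surface, with canonical bundle $K$, and it determines a spin structure $K^{1/2}$. In a conformal coordinate $z$ we write $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, and we denote the Euclidean area element by $d^2z$.

The global Weierstrass representation (see [Ta], [GS]) reads
$$dX=F^*\begin{pmatrix}0&dz\\ d\bar z&0\end{pmatrix}F,\qquad F=\begin{pmatrix}\Psi_1&-\bar\Psi_2\\ \Psi_2&\bar\Psi_1\end{pmatrix}.\tag{1}$$
Here $\bar\Psi_1,\Psi_2$ are sections of $K^{1/2}$ which satisfy the Dirac equation
$$\partial\Psi_1=U\Psi_2,\qquad \bar\partial\Psi_2=-U\Psi_1\tag{2}$$
with a real potential $U$. The induced metric is $e^{2\alpha}|dz|^2$, where $e^\alpha=|\Psi_1|^2+|\Psi_2|^2$.

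Put $\Theta=(F^*)^{-1}dF^*=e^{-\alpha}F\,dF^*$. By (2),
$$\Theta=\begin{pmatrix}*&*\\-\kappa&0\end{pmatrix}dz+\begin{pmatrix}0&\bar\kappa\\ *&*\end{pmatrix}d\bar z,\qquad \kappa=e^{-\alpha}(\bar\Psi_1\partial\Psi_2-\Psi_2\partial\bar\Psi_1).\tag{3}$$
Differentiating (1) gives $\kappa=e^{-\alpha}\langle X_{zz},N\rangle$, where $N=e^{-\alpha}F^*\operatorname{diag}(1,-1)F$ is the unit normal. Thus $\kappa$ is the conformal **Hopf differential** of [BuPP]. It is a section of $K^{3/2}\bar K^{-1/2}$, and its zeros are the umbilics. The Gauss–Bonnet theorem gives
$$4\int_M|\kappa|^2d^2z=T+4\pi(g-1).\tag{4}$$
In particular $\kappa\not\equiv0$ for $g\ge1$.

## 3. Bloch functions and Bloch varieties

Let $\mathcal R_r$ be the space of isomorphism classes of irreducible flat complex vector bundles of rank $r$ on $M$. Equivalently, it is the space of conjugacy classes of irreducible representations $\pi_1(M)\to GL_r(\mathbb C)$. For $g\ge2$ it is a complex manifold of dimension $2r^2(g-1)+2$, with tangent space $H^1(M,\operatorname{End}E)$ at $E$ [Go]. Local charts are given by holomorphic families of smooth flat connections on a fixed bundle.

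**Definition 1.** A **Bloch function** with multiplier $E$ is a section $u$ of $\mathbb C^2\otimes E$ such that
$$du=dX\cdot\varphi$$
for some section $\varphi$ of $\mathbb C^2\otimes E$. The **Bloch variety** $\Gamma_r(X)\subset\mathcal R_r$ consists of all $E$ which admit a non-zero Bloch function.

To compare this with [GS], put $\psi=F\varphi$. The form $dX\cdot\varphi$ is closed exactly when $\psi$ solves the Dirac equation (2). Its two components are then, up to sign, the forms $d\Omega_1,d\Omega_2$ of [GS]. So we are considering those Bloch solutions of the Dirac equation whose integrals $\Omega_1,\Omega_2$ can be chosen with the same multiplier.

On a torus a non-trivial flat line bundle has $H^1(M,E)=0$, and this extra condition is void. Hence, away from the trivial multiplier, $\Gamma_1(X)$ is the curve of [GS], shifted by the sign character of $\Psi$. From now on $g\ge2$.

**Lemma 1.** *A section $u=F^*v$ is a Bloch function if and only if*
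$$Dv:=\begin{pmatrix}\bar\partial&\bar\kappa\\-\kappa&\partial\end{pmatrix}\begin{pmatrix}v_1\\v_2\end{pmatrix}=0.\tag{5}$$
*Here $v_1$ is a section of $K^{-1/2}\otimes E$ and $v_2$ is a section of $\bar K^{-1/2}\otimes E$.*

*Proof.* We have $du=F^*(dv+\Theta v)$. By (1), $u$ is a Bloch function exactly when the first component of $dv+\Theta v$ has type $(1,0)$ and the second has type $(0,1)$. Now use (3). ∎

Next we describe large twists. Let $\Lambda\subset H^0(K)$ be the lattice of holomorphic 1-forms $\nu$ such that all periods of $\nu-\bar\nu$ lie in $2\pi i\mathbb Z$. Fix a base point $p_0$ and put
$$e_\nu(p)=\exp\int_{p_0}^p(\nu-\bar\nu),\qquad e_\nu:M\to S^1 .$$
Let $L_\nu$ be the trivial line bundle with the flat connection $d-\bar\nu$. The bundles $L_\nu$ form a discrete cocompact subgroup of $\mathcal R_1=(\mathbb C^*)^{2g}$.

The substitution $w_1=e_\nu v_1$, $w_2=v_2$ turns equation (5) on $E\otimes L_\nu$ into the following equation on $E$:
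$$\bar\partial w_1+\bar k\,w_2=0,\qquad \partial w_2-k\,w_1=0,\qquad k=\kappa\,\bar e_\nu .\tag{6}$$

We always write $\nu=t\omega$, where $t>0$ and $\|\omega\|=1$ in a fixed norm. Let $W^m$ denote the $L^2$ Sobolev space of order $m$, taken with respect to the hyperbolic metric. Put
$$\epsilon_\nu=\sup\Big\{\Big|\int_M e_\nu f_1f_2\,dA\Big|:\ \|f_1\|_{W^1},\|f_2\|_{W^1}\le1\Big\}.$$
Multiplication by $k$ or $\bar k$ has norm $O(\epsilon_\nu)$ as a map $W^1\to W^{-1}$.

**Lemma 2.** *We have $\epsilon_\nu\to0$ as $t\to\infty$. If $\omega$ stays in a compact set of forms with simple zeros, then $\epsilon_\nu=O(t^{-3/4})$.*

The proof is given in the Appendix.

**Lemma 3.** *Suppose that $E_n\to E$ in $\mathcal R_r$, that $\nu_n\to\infty$, and that $E_n\otimes L_{\nu_n}\in\Gamma_r(X)$. Then $K^{-1/2}\otimes E$ has a non-zero holomorphic section, or $\bar K^{-1/2}\otimes E$ has a non-zero antiholomorphic section.*

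*Proof.* Represent the $E_n$ by a convergent sequence of connections, and take solutions of (6) with $L^2$ norm one. By ellipticity they are bounded in $W^1$, so a subsequence converges in $L^2$ to some $w\ne0$. By Lemma 2 the terms containing $k$ tend to zero in $W^{-1}$. Hence $\bar\partial w_1=0$ and $\partial w_2=0$. ∎

**Theorem 1.** *Let $X$ be an immersion of a closed surface of genus $g\ge2$.*

1. *$\Gamma_r(X)$ is invariant under all conformal transformations which keep the surface in $\mathbb R^3$.*
2. *$\Gamma_r(X)$ is a closed analytic subset of $\mathcal R_r$. Each of its irreducible components has dimension at least $2r(r-2)(g-1)+1$.*
3. *$\Gamma_1(X)$ is finite.*

*Proof.* **Step 1.** Translations, dilations and the map $X\mapsto-X$ do not change the Bloch functions. A rotation $X\mapsto SXS^{-1}$, with $S\in SU(2)$, replaces $u$ by $Su$. It remains to treat the inversion $X\mapsto X^{-1}=X/|X|^2$. If $du=dX\cdot\varphi$, then
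$$d(X^{-1}u)=-X^{-1}dX\,X^{-1}u+X^{-1}dX\,\varphi=d(X^{-1})\cdot(u-X\varphi).$$
So $X^{-1}u$ is a Bloch function of the inverted surface, with the same multiplier.

**Step 2.** The operators (5) form, locally on $\mathcal R_r$, a holomorphic family of elliptic operators. By Riemann–Roch their index is $-4r(g-1)$. After the usual finite-dimensional reduction, $\Gamma_r$ is locally the set where a holomorphic matrix with $l$ columns and $l+4r(g-1)$ rows has rank less than $l$. The components of such a set have codimension at most $4r(g-1)+1$. This proves the second claim.

**Step 3.** A divergent sequence in $\mathcal R_1$ has a subsequence of the form $E_n\otimes L_{\nu_n}$, with $E_n$ convergent and $\nu_n\to\infty$. For a flat line bundle $E$ the degree of $K^{-1/2}\otimes E$ is negative, so neither alternative of Lemma 3 can hold. Hence $\Gamma_1$ is a compact analytic subset of $(\mathbb C^*)^{2g}$, and is therefore finite. ∎

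**Definition 2.** The **spectral curve** $\Sigma(X)$ is the union of the one-dimensional irreducible components of $\Gamma_2(X)$.

By Theorem 1 the spectral curve is conformally invariant. It is not yet clear that it contains any points.

## 4. The spectral curve near infinity and the Willmore functional

### 4.1. The Fuchsian point

Write $M$ as a quotient of the upper half-plane, with coordinate $z$. The spin structure amounts to a lift of the Fuchsian group to $SL_2(\mathbb R)$. Let $E_0\in\mathcal R_2$ be the flat bundle defined by this lift.

The vector $\phi=(z,1)^t$ is a holomorphic section of $K^{-1/2}\otimes E_0$, and $\bar\phi$ is an antiholomorphic section of $\bar K^{-1/2}\otimes E_0$. Since $\phi$ has no zeros, it gives an exact sequence
$$0\to\mathcal O\to K^{-1/2}\otimes E_0\to K^{-1}\to0.\tag{7}$$
Thus $\phi$ spans the kernel of $\bar\partial$. By Serre duality and Riemann–Roch, the cokernel of $\bar\partial$ is dual to
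$$Z=H^0(K^{3/2}\otimes E_0^*),\qquad \dim Z=4g-3 .$$

The elements of $Z$ are
$$\beta=\det\big(\sigma\phi_z+(\tfrac12\sigma_z+q)\phi,\ \cdot\ \big),\qquad \sigma\in H^0(K),\quad q\in H^0(K^2).$$
Indeed, this expression has weight $3$ under $SL_2(\mathbb R)$, it depends injectively on $(\sigma,q)$, and the dimensions agree. We write $\beta=(\sigma,q)$. Then
$$\beta(\phi)=\sigma,\qquad \beta(\bar\phi)=(z-\bar z)\big(q+\tfrac12\nabla\sigma\big),\qquad \nabla\sigma=\sigma_z+\frac{2\sigma}{z-\bar z}.\tag{8}$$

Choose a chart of $\mathcal R_2$ at $E_0$, given by a holomorphic family of flat connections $d+\mathcal A$. Put $P_1=\bar\partial+\mathcal A^{0,1}$ on $K^{-1/2}\otimes E_0$, and $P_2=\partial+\mathcal A^{1,0}$ on $\bar K^{-1/2}\otimes E_0$.

Choose a functional $\lambda_1$, given by integration against a smooth section, with $\lambda_1(\phi)=1$. Choose a linear map $\iota_1$ from $Z^*$ to smooth sections such that $\int\beta(\iota_1\xi)\,d^2z=\xi(\beta)$. Let $\lambda_2$ and $\iota_2$ be their complex conjugates, so that $\iota_2$ is defined on $\bar Z^*$.

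For $i=1,2$ the map
$$(w,\xi)\mapsto(P_iw-\iota_i\xi,\ \lambda_iw)$$
is invertible at $\mathcal A=0$, and hence for all small $\mathcal A$. By elliptic regularity this holds in Sobolev spaces of every order. Write the inverse as
$$(f,s)\mapsto(G_if+s\phi_i,\ sx_i-R_if).$$
All the objects so defined depend holomorphically on $\mathcal A$, and
$$P_iG_if=f-\iota_iR_if,\qquad P_i\phi_i=\iota_ix_i,\qquad w=G_iP_iw+\lambda_i(w)\phi_i .\tag{9}$$

The operator $G_i$ is bounded from $W^m$ to $W^{m+1}$ for every $m$, and the section $\phi_i$ is smooth. The operator $R_i$ is bounded on every $W^m$, so it is given by integration against smooth sections. At $\mathcal A=0$ we have
$$\phi_1=\phi,\qquad \phi_2=\bar\phi,\qquad x_1=x_2=0,\qquad (R_1f)(\beta)=\int\beta(f)\,d^2z .$$

**Lemma 4.** *The map $x=(x_1,x_2)$, with values in $Z^*\oplus\bar Z^*$, is a holomorphic coordinate system on $\mathcal R_2$ near $E_0$.*

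*Proof.* Differentiating $P_i\phi_i=\iota_ix_i$ at $\mathcal A=0$ gives
$$\dot x_1(\beta)=\int\beta(\dot{\mathcal A}^{0,1}\phi)\,d^2z,\qquad \dot x_2(\bar\beta)=\int\bar\beta(\dot{\mathcal A}^{1,0}\bar\phi)\,d^2z .\tag{10}$$
Up to constants, these are the Poincaré pairings of $[\dot{\mathcal A}]\in H^1(M,\operatorname{End}E_0)$ with the closed form $\phi\otimes\beta\,dz$ and with its conjugate.

Decompose $\operatorname{End}E_0=\mathbb C\oplus\operatorname{Sym}^2E_0$. The trace of $\phi\otimes\beta\,dz$ is $\sigma\,dz$. Its traceless part is
$$\big(\tfrac12(\sigma\phi^2)_z+q\phi^2\big)dz,$$
which is cohomologous to $q\phi^2dz$ because $\sigma\phi^2$ is a global section of $\operatorname{Sym}^2E_0$.

By the Eichler–Shimura theorem [Sh, Ch. 8], the map $q\mapsto[q\phi^2dz]$ and its conjugate give an isomorphism
$$H^0(K^2)\oplus\overline{H^0(K^2)}\to H^1(M,\operatorname{Sym}^2E_0).$$
Together with the Hodge decomposition of $H^1(M,\mathbb C)$, this shows that (10) is an isomorphism. ∎

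Let $E(x)$ be the flat bundle with coordinates $x$. We fix $r_0$ so that everything above is defined on a neighbourhood of $\mathcal U=\{|x_1|,|x_2|\le r_0\}$. We write $(R_1f)(\beta)=\int\beta_x(f)\,d^2z$, where $\beta_x$ is a smooth section and $\beta_0=\beta$.

### 4.2. Reduction to a matrix

**Lemma 5.** *For all large $\nu\in\Lambda$ there are holomorphic maps $a_1,b_1:\mathcal U\to Z^*$ and $a_2,b_2:\mathcal U\to\bar Z^*$ with the following property. The bundle $E(x)\otimes L_\nu$ lies in $\Gamma_2(X)$ if and only if the system*
$$s_1(x_1+a_1)+s_2b_1=0,\qquad s_1b_2+s_2(x_2+a_2)=0\tag{11}$$
*has a non-zero solution $(s_1,s_2)\in\mathbb C^2$. Up to errors $O(\epsilon_\nu^2)$, uniform on $\mathcal U$,*
$$b_1=R_1\bar k\phi_2,\quad b_2=-R_2k\phi_1,\quad a_1=R_1\bar kG_2k\phi_1,\quad a_2=R_2kG_1\bar k\phi_2 .\tag{12}$$

*Proof.* Let $G,R,\Phi$ be the diagonal matrices with entries $G_i,R_i,\phi_i$. Put
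$$Q=\begin{pmatrix}0&\bar k\\-k&0\end{pmatrix},\qquad Y=GQ .$$
By (9), equation (6) on $E(x)$ is equivalent to the existence of $s\in\mathbb C^2$ with
$$w=\Phi s-Yw,\qquad \operatorname{diag}(x_1,x_2)\,s+RQw=0 .$$

The operator $Y$ is bounded on $L^2$, uniformly in $\nu$ and $x$. Its square factors as
$$L^2\xrightarrow{\,GQ\,}W^1\xrightarrow{\,Q\,}W^{-1}\xrightarrow{\,G\,}L^2,$$
so $\|Y^2\|=O(\epsilon_\nu)$. Hence $1+Y$ has a uniformly bounded inverse for large $\nu$, and
$$w=(1+Y)^{-1}\Phi s .$$
We obtain (11) with
$$\begin{pmatrix}a_1&b_1\\b_2&a_2\end{pmatrix}=RQ(1+Y)^{-1}\Phi=RQ\Phi-RQY\Phi+RQY(1+Y)^{-1}Y\Phi .$$
The first two terms on the right give (12). In the last term, the functional $RQY$ on $L^2$ and the vector $Y\Phi\in L^2$ both have norm $O(\epsilon_\nu)$. ∎

**Lemma 6.** *Let $\nu=t\omega$, where $\omega$ stays in a compact set of forms with simple zeros $p_1,\dots,p_{2g-2}$. Then, uniformly on $\mathcal U$,*
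$$t\,b_1(x)(\beta)=\pi\sum_j\frac{e_\nu\,\bar\kappa\,\beta_x(\phi_2)}{|\omega_z|}(p_j)+O(t^{-1/2}),$$
$$t\,a_1(x)(\beta)=-\int_M\frac{|\kappa|^2\beta_x(\phi_1)}{\omega}\,d^2z+O(t^{-1/4}).$$
*Similar formulas hold for $b_2$ and $a_2$. At $x=0$ the leading terms of $b_2$ and $a_2$ are those of $-\bar b_1$ and $\bar a_1$.*

Here $\omega$ also denotes the coefficient of the form in the coordinate $z$. The proof is given in the Appendix. Lemmas 5 and 6 use only that $\kappa$ is smooth.

### 4.3. The handles

Call a sequence $\nu_n=t_n\omega_n$ in $\Lambda$ **regular** if it has the following properties.

* We have $t_n\to\infty$ and $\omega_n\to\omega$.
* The zeros $p_1,\dots,p_{2g-2}$ of $\omega$ are simple, and at least one of them is not an umbilic.
* The value of $e_{\nu_n}$ at the zero of $\omega_n$ near $p_j$ converges to some $\theta_j\in S^1$.

A generic holomorphic form has simple zeros, and every point of $M$ is a zero of some non-zero holomorphic form. Since $\kappa\not\equiv0$, forms $\omega$ with the second property exist. Each of them is the limit direction of a regular sequence, because $\Lambda$ is a lattice of full rank.

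For a regular sequence define $A,B\in Z^*$ by
$$A(\sigma,q)=\int_M|\kappa|^2\,\frac{\sigma}{\omega}\,d^2z,\qquad B=\sum_jm_j\ell_j,\tag{13}$$
where
$$\ell_j(\sigma,q)=\big(q+\tfrac12\nabla\sigma\big)(p_j),\qquad m_j=\pi\theta_j\,\frac{(z-\bar z)\,\bar\kappa}{|\omega_z|}(p_j).$$
By Lemma 6 and (8), at $x=0$ we have
$$t_n(a_1,b_1,b_2,a_2)\to(-A,\ B,\ -\bar B,\ -\bar A).\tag{14}$$

**Lemma 7.**

1. *The functionals $\ell_j$ are linearly independent. Their restrictions to the subspace $\sigma=0$ satisfy, up to a factor, exactly one relation, namely $\sum_j\ell_j/\omega_z(p_j)=0$.*
2. *For $\mu\in\Lambda$ the sequence $\nu_n+\mu$ is regular, with the same $\omega$ and with phases $\theta_je_\mu(p_j)$. One can choose $\mu$ so that $e_\mu(p_1)\ne e_\mu(p_2)$.*

*Proof.* The quadratic differentials which vanish at all $p_j$ form the space $\omega H^0(K)$, of dimension $g$. So the restrictions of the $2g-2$ functionals have rank $2g-3$. The relation between them is the residue theorem for $q/\omega$. On $(\sigma,q)=(\omega,0)$ the same combination takes the value $g-1\ne0$. This proves the first claim.

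Adding $\mu$ moves the zeros by $O(1/t_n)$. They are critical points of the phase of $e_{\nu_n}$, so this phase changes only by $O(1/t_n)$. This gives the new phases. If $e_\mu(p_1)=e_\mu(p_2)$ for all $\mu$, then $p_1$ and $p_2$ have the same image in the Jacobian, which contradicts Abel's theorem. ∎

**Theorem 2.** *Let $\nu_n=t_n\omega_n$ be a regular sequence. There are a neighbourhood $\mathcal V$ of $x=0$ and a constant $c_1>0$ such that, for large $n$, the set*
$$\mathcal H_n=\{x\in\mathcal V:\ E(x)\otimes L_{\nu_n}\in\Gamma_2(X)\}$$
*is a smooth complex curve. It has a global coordinate $s$, whose range contains the annulus $(c_1t_n)^{-1}\le|s|\le c_1t_n$. Locally uniformly in $s\in\mathbb C^*$,*
$$t_nx_1(s)\to A-sB,\qquad t_nx_2(s)\to\bar A+s^{-1}\bar B,\qquad B\ne0 .\tag{15}$$
*In particular $\Sigma(X)$ is not empty and contains all these handles. The centre $(A,\bar A)$ of the conic (15) gives the Willmore functional:*
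$$T=4A(\omega,0)-4\pi(g-1).$$

*Proof.* We omit the index $n$.

**Step 1.** Some $m_j$ is non-zero, so $B\ne0$ by Lemma 7. By Lemma 6 and the Cauchy estimates, the maps $a_i,b_i$ and their first derivatives are bounded by $C/t$ on $\mathcal U'=\{|x_i|\le r_0/2\}$.

By (14) there is $c>0$ such that, for all small $r$ and large $t$,
$$|b_1|,|b_2|\ge c/t\qquad\text{on }\mathcal V=\{|x_i|<r\}.$$
We may also assume that $b_1(x)(\beta_*)\ne0$ on $\mathcal V$, for a fixed $\beta_*\in Z$ with $B(\beta_*)\neq0$.

**Step 2.** On $\mathcal V$ a non-zero solution of (11) has $s_1s_2\ne0$. With $s=s_2/s_1$ the system becomes
$$x_1=-a_1(x)-s\,b_1(x),\qquad x_2=-a_2(x)-s^{-1}b_2(x).\tag{16}$$
For $x\in\mathcal V$ and large $t$, it forces $|s|^{\pm1}<2rt/c$.

For $s$ in this annulus, the size and the Lipschitz constant of the right-hand side of (16) are at most $C(1/t+2r/c)$. If $r$ is small and $t$ is large, the right-hand side is thus a contraction of $\mathcal U'$. So (16) has a unique solution $x(s)\in\mathcal U'$. It is holomorphic in $s$, and
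$$|x(s)|\le C\,(1+|s|+|s|^{-1})/t .\tag{17}$$

Hence $\mathcal H_n$ is the part of the image of $s\mapsto x(s)$ which lies in $\mathcal V$. By (17) it contains the image of the stated annulus, if $c_1$ is small. On $\mathcal H_n$ the parameter is recovered holomorphically by
$$s=-\frac{(x_1+a_1)(\beta_*)}{b_1(\beta_*)} .$$
So $\mathcal H_n$ is a smooth curve with coordinate $s$.

**Step 3.** For $s$ in a compact subset of $\mathbb C^*$ we have $x(s)=O(1/t)$. Replacing $x(s)$ by $0$ in $a_i$ and $b_i$ therefore costs $O(t^{-2})$. Now (15) follows from (14) and (16). The formula for $T$ follows from (13) and (4). ∎

Thus $T$ appears, as it does for tori, in the first correction to the position of the curve at infinity. It is now one member of the family of conformally invariant integrals $\int|\kappa|^2\sigma/\omega\;d^2z$.

## 5. The spectral curve as a complete conformal invariant

For a marked complex structure $J$ on $M$, of either orientation, let $\operatorname{Hol}(J)$ be the set of holonomies of the complex projective structures on $(M,J)$. It is a subset of the $PSL_2(\mathbb C)$ character variety. We use the main theorem of [Ba]:

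*If $J$ and $J'$ are distinct marked complex structures, with equal or opposite orientations, then $\operatorname{Hol}(J)\cap\operatorname{Hol}(J')$ is discrete.*

We also need a classical observation. Let $E\in\mathcal R_2$, and let $w\ne0$ be a holomorphic section of $K^{-1/2}\otimes E$. Then $w\wedge\partial w$ is a holomorphic section of the degree zero bundle $\det E$. It is not identically zero, since $E$ is irreducible. So it has no zeros, and $[w]$ is the developing map of a projective structure. Hence the projective class $\mathbb PE$ lies in $\operatorname{Hol}(J)$. In the same way, an antiholomorphic section of $\bar K^{-1/2}\otimes E$ gives $\mathbb PE\in\operatorname{Hol}(-J)$.

**Theorem 3.** *Let $X,X'$ be immersions of a closed oriented surface $M$ of genus $g\ge2$. If $g=2$, assume that the set of non-umbilic points of $X$ is connected. Then the following are equivalent.*

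1. *$\Sigma(X)=\Sigma(X')$.*
2. *After composing $X'$ with a diffeomorphism isotopic to the identity, the two immersions induce the same conformal structure and the same spin structure, and $\kappa'=e^{i\vartheta}\kappa$ for a real constant $\vartheta$.*

*Without the assumption in genus two, $\Sigma(X)$ still determines the conformal structure, the spin structure, $|\kappa|$ and $T$.*

*Proof.* Diffeomorphisms isotopic to the identity act trivially on $\mathcal R_2$. A constant phase of $\kappa$ is absorbed in (5) by the substitution $v_2\mapsto e^{i\vartheta}v_2$. So the second statement implies the first.

Assume now that $\Sigma(X)=\Sigma(X')$. Primes denote objects belonging to $X'$.

**Step 1. The conformal structure.** Choose a regular sequence for $X$ such that $B$ does not vanish on the subspace $\sigma=0$. This is possible by Lemma 7. Indeed, if $B$ vanishes there, then the vector $(m_j)$ is a non-zero multiple of $(1/\omega_z(p_j))$, and a shift by $\mu$ destroys this proportionality.

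We follow the handles outwards. After passing to a subsequence, $t_nb_1$ converges on $\mathcal U'$ to a holomorphic map $b^\infty$ with $b^\infty(0)=B$. Put $s=t_n\xi$ in (16), where $0<|\xi|<c_1$. The fixed points $x(t_n\xi)$ converge to the solution $x^\infty(\xi)$ of
$$x_1=-\xi\,b^\infty(x),\qquad x_2=0 .$$
This solution is holomorphic in the disc $|\xi|<c_1$, and its derivative at $0$ is $(-B,0)$.

By (10) and (8), a scalar variation $\dot{\mathcal A}$ gives a functional $\dot x_1$ which vanishes on the subspace $\sigma=0$. Hence the curve $\xi\mapsto\mathbb PE(x^\infty(\xi))$ is not constant. Since $x_2=0$ on it, we have $P_2\phi_2=0$. So this curve lies in $\operatorname{Hol}(-J)$.

On the other hand, $E(x(t_n\xi))\otimes L_{\nu_n}$ lies in $\Sigma(X)\subset\Gamma_2(X')$. Passing to a subsequence, write $L_{\nu_n}=N_n\otimes L'_{\nu_n'}$, where $N_n$ converges in $\mathcal R_1$ and $\nu_n'\to\infty$ in $\Lambda'$. Lemma 3, applied to $X'$, gives
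$$\mathbb PE(x^\infty(\xi))\in\operatorname{Hol}(J')\cup\operatorname{Hol}(-J')\qquad(0<|\xi|<c_1).$$

So $\operatorname{Hol}(-J)$ meets one of these two sets in uncountably many points. The structures $-J$ and $J'$ have opposite orientations, so they are distinct. By Baba's theorem, $-J$ and $-J'$ coincide as marked structures. After an isotopy we may assume that $J=J'$.

**Step 2. The spin structure.** Apply Lemma 3 to $X'$ and the bundles $E(x(1))$, which converge to $E_0$. Since $E_0$ is real, both alternatives give a non-zero holomorphic section of $K'^{-1/2}\otimes E_0$.

Write $K'^{-1/2}=K^{-1/2}\otimes N$, where $N^2$ is trivial. Tensoring (7) with $N$ shows that $H^0(N)\ne0$. So $N$ is trivial. From now on $E_0$ and the coordinates $x$ are the same for both immersions.

**Step 3. The conics.** Take any regular sequence for $X$, and apply Lemmas 5 and 6 also to $X'$. At the points $x(s)$ of $\mathcal H_n$, the system (11) for $X'$ has a non-zero solution. This implies
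$$(x_1+a_1')\otimes(x_2+a_2')=b_1'\otimes b_2' .$$
Multiply by $t_n^2$ and let $n\to\infty$. By (14) and (15),
$$(A-A'-sB)\otimes(\bar A-\bar A'+s^{-1}\bar B)=-B'\otimes\bar B'\qquad(s\in\mathbb C^*).$$

The coefficient of $s$ gives $A=A'$. The constant term then gives $B\otimes\bar B=B'\otimes\bar B'$. The $\ell_j$ are linearly independent, and the phases $\theta_j$ are the same for both immersions. Therefore
$$\bar\kappa(p_j)\,\kappa(p_l)=\bar\kappa'(p_j)\,\kappa'(p_l)\qquad\text{for all }j,l.\tag{18}$$

Exchanging the roles of $X$ and $X'$, we see that (18) holds for every $\omega$ with simple zeros. (If all the zeros are umbilics of both immersions, it is trivial.) The zeros of such forms are dense in $M$. Hence $|\kappa|=|\kappa'|$ everywhere, and $T=T'$ by (4).

**Step 4. The case $g\ge3$.** Consider the pairs $(p,\tilde p)$ of distinct points which are not exchanged by a hyperelliptic involution. They form a connected dense open subset of $M\times M$, and each such pair imposes two independent conditions on $H^0(K)$. So the triples $(p,\tilde p,[\omega])$ with $\omega(p)=\omega(\tilde p)=0$ form a connected complex manifold, fibred over this subset with fibre $\mathbb P^{g-3}$.

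The triples in which $\omega$ has a multiple zero form an analytic subset. It is a proper subset, because a form with $2g-2\ge4$ simple zeros has an admissible pair of zeros. Hence (18) holds for a dense set of pairs, and by continuity for all pairs. Fixing $p$ with $\kappa(p)\ne0$, we obtain $\kappa'=e^{i\vartheta}\kappa$.

**Step 5. The case $g=2$.** Here (18) compares only points exchanged by the hyperelliptic involution, so we need the next term of the expansion.

Let $p_1$ be neither an umbilic nor a Weierstrass point. Take a regular sequence whose limit $\omega$ has the zeros $p_1,p_2$. By (18) we may multiply $\kappa'$ by a constant phase so that $\kappa'(p_j)=\kappa(p_j)$ for $j=1,2$.

Put $\Delta a=a_1'-a_1$ and $\Delta b=b_1'-b_1$. By Lemma 6 both are $o(1/t)$, uniformly on $\mathcal U$. By the Cauchy estimates the same is true of their derivatives on $\mathcal U'$.

Let $s=\pm1$ and $x=x(s)=O(1/t)$. Since $|b_1'(x)|\ge c/t$, the system (11) for $X'$ gives $x_1+a_1'+s'b_1'=0$ for some $s'\in\mathbb C$. Subtracting the first equation of (16), we get
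$$\Delta a(x)+s\,\Delta b(x)=(s-s')\,b_1'(x).$$
Hence $s-s'=o(1)$.

Choose $\sigma\in H^0(K)$ not proportional to $\omega$, so that $\sigma(p_j)\ne0$ for $j=1,2$. Evaluate the last identity on $\beta_n=(0,\omega_n\sigma)$. By Lemma 8 of the Appendix, $b_1'(0)(\beta_n)=O(t^{-2})$, and so $b_1'(x)(\beta_n)=O(t^{-2})$. Replacing $x$ by $0$ on the left costs $o(t^{-2})$. Thus
$$\big(\Delta a(0)+s\,\Delta b(0)\big)(\beta_n)=o(t^{-2})\qquad\text{for }s=\pm1 .$$
It follows that $\Delta b(0)(\beta_n)=o(t^{-2})$.

We have $|\kappa|=|\kappa'|$, and $\kappa=\kappa'$ at $p_1,p_2$. So Lemma 8 turns this estimate into
$$\sum_{j=1}^2\theta_j\,\frac{(z-\bar z)\,\sigma\,\partial(\bar\kappa'-\bar\kappa)}{|\omega_z|}(p_j)=0 .$$
By Lemma 7 we can change the ratio $\theta_1/\theta_2$, so each term vanishes. Therefore $\partial(\bar\kappa'/\bar\kappa)=0$ at $p_1$.

By continuity, $\bar\kappa'/\bar\kappa$ is antiholomorphic on the whole non-umbilic set. It has modulus one and this set is connected, so it is constant. ∎

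To draw the geometric conclusion, we recall three facts from [BuPP, Section 3].

* A conformal immersion has a Schwarzian derivative $c$. The difference of two Schwarzian derivatives is a quadratic differential.
* The pair $(\kappa,c)$ determines the immersion up to a conformal transformation.
* This pair satisfies the conformal Gauss and Codazzi equations
$$\tfrac12c_{\bar z}=3\bar\kappa_z\kappa+\bar\kappa\kappa_z,\qquad \operatorname{Im}\mathcal W=0,\qquad\text{where }\ \mathcal W=\kappa_{\bar z\bar z}+\tfrac12\bar c\kappa .$$

The immersion is **isothermic** if $\operatorname{Im}(\bar q\kappa)=0$ for some non-zero $q\in H^0(K^2)$. It is **constrained Willmore** if $\mathcal W=\operatorname{Re}(\bar q\kappa)$ for some $q\in H^0(K^2)$.

**Corollary 1.** *Under the assumptions of Theorem 3, suppose that $X$ is neither isothermic nor constrained Willmore. Then $\Sigma(X)=\Sigma(X')$ if and only if $X'$ is obtained from $X$ by a conformal transformation and a reparametrization isotopic to the identity.*

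*Proof.* One direction is Theorem 1. For the other, Theorem 3 gives $\kappa'=e^{i\vartheta}\kappa$. The Gauss equation shows that $q=c'-c$ is holomorphic. The Codazzi equation for $X'$ then reads
$$\mathcal W\sin\vartheta+\tfrac12\operatorname{Im}(e^{i\vartheta}\bar q\kappa)=0 .$$
If $\sin\vartheta\ne0$, then $X$ is constrained Willmore. So $\sin\vartheta=0$, and then $q=0$, because $X$ is not isothermic. Thus $c'=c$ and $\kappa'=\pm\kappa$. The sign is changed by a reflection. ∎

The two excluded classes are those which have classical associated families. The proof shows that an immersion with the same spectral curve as $X$ must be a closed member of such a family.

**Example 1. Surfaces of constant mean curvature.** Let $X$ have constant mean curvature $H$ in $\mathbb R^3$ or in the unit sphere $S^3$. In the second case we regard it as a surface in $\mathbb R^3$ by stereographic projection. Let $K_0\in\{0,1\}$ be the ambient curvature, let $e^{2\alpha}|dz|^2$ be the induced metric, and put $h=\frac12\sqrt{H^2+K_0}$. The Gauss and Codazzi equations are
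$$\alpha_{z\bar z}+h^2e^{2\alpha}=|\kappa|^2,\qquad (e^\alpha\kappa)_{\bar z}=0 .$$

For every $\lambda\in\mathbb C^*$ these are the compatibility conditions of the system
$$\partial v=\begin{pmatrix}-\alpha_z&\lambda^{-1}he^\alpha\\ \kappa&0\end{pmatrix}v,\qquad \bar\partial v=\begin{pmatrix}0&-\bar\kappa\\-\lambda he^\alpha&-\alpha_{\bar z}\end{pmatrix}v .$$
This is the associated family of flat $SL_2(\mathbb C)$ connections [Hi], [He1].

The second row of the first equation and the first row of the second equation together form (5). So a fundamental matrix of the system is a solution of (5) with values in the dual flat bundle. An $SL_2(\mathbb C)$ bundle is isomorphic to its dual. Hence every irreducible member of the family belongs to $\Gamma_2(X)$. For $g\ge2$ the generic member is irreducible (see [He1], [He2]).

## 6. Appendix. Oscillatory integrals

All the estimates rest on the identity $\partial e_\nu=t\omega\,e_\nu$.

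When the zeros of $\omega$ are simple, let $\varrho$ be the distance to the set of zeros, so that $|\omega|\ge c\varrho$. Put $\delta=t^{-1/2}$. Choose a cut-off function $\chi$ which equals $0$ for $\varrho\le\delta$, equals $1$ for $\varrho\ge2\delta$, and satisfies $|\nabla\chi|\le C/\delta$.

### 6.1. Proof of Lemma 2

Suppose that $t\to\infty$ and that $\omega$ converges. For a smooth $f$ supported away from the zeros of the limit form, integration by parts gives $\int e_\nu f\,dA=O(1/t)$. Such functions are dense in $L^1$, so $\int e_\nu f\,dA\to0$ for every $f\in L^1$. The convergence is uniform on compact subsets of $L^1$. By Rellich's theorem, the products $f_1f_2$ in the definition of $\epsilon_\nu$ form a relatively compact subset of $L^1$. This proves the first claim.

Now let the zeros be simple, and put $f=f_1f_2$. By the Sobolev and Hölder inequalities,
$$\|f\|_{L^4}+\|\nabla f\|_{L^{8/5}}\le C .$$
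Split $f=(1-\chi)f+\chi f$ and integrate by parts in the second term. We get
$$\Big|\int e_\nu f\,dA\Big|\le C\|1-\chi\|_{L^{4/3}}+\frac Ct\Big(\|\varrho^{-1}\|_{L^{8/3}(\varrho>\delta)}+\|\varrho^{-2}\|_{L^{4/3}(\varrho>\delta)}\Big).$$
The right-hand side is at most
$$C\big(\delta^{3/2}+t^{-1}\delta^{-1/4}+t^{-1}\delta^{-1/2}\big)=O(t^{-3/4}).\qquad∎$$

### 6.2. Proof of Lemma 6

By Lemma 2 the errors in (12) are $O(t^{-3/2})$.

The critical points of the phase of $e_\nu$ are the zeros $p_j$. Near $p_j$ the quadratic part of this phase is $t\operatorname{Im}\big(\omega_z(p_j)(z-z(p_j))^2\big)$, which has signature zero. So for a smooth density $f$ the stationary phase formula reads
$$\int_Me_\nu f\,d^2z=\frac\pi t\sum_j\frac{e_\nu f}{|\omega_z|}(p_j)+O(t^{-2}).\tag{19}$$
Taking $f=\bar\kappa\,\beta_x(\phi_2)$ gives the formula for $b_1$.

For $a_1$, put $f=\kappa\phi_1$ and $h=\chi f/\omega$. Then
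$$k\phi_1=-t^{-1}P_2(\bar e_\nu h)+\bar e_\nu\,\tilde f,\qquad \tilde f=(1-\chi)f+t^{-1}P_2h .$$
We have
$$\|h\|_{L^1}\le C,\qquad \|\tilde f\|_{L^2}\le C(\delta+t^{-1}\delta^{-1})=O(t^{-1/2}).$$
By (9),
$$G_2k\phi_1=-t^{-1}\bar e_\nu h+t^{-1}\lambda_2(\bar e_\nu h)\,\phi_2+G_2(\bar e_\nu\tilde f).$$

Apply $R_1\bar k$ to the three terms.

* The first term gives $-t^{-1}\int\chi\,|\kappa|^2\beta_x(\phi_1)/\omega\;d^2z$. Removing $\chi$ costs $O(\delta/t)=O(t^{-3/2})$.
* The second term gives $O(\epsilon_\nu/t)=O(t^{-7/4})$.
* The third term gives $O(\epsilon_\nu\|\tilde f\|_{L^2})=O(t^{-5/4})$.

This proves the formula for $a_1$.

The entries $b_2$ and $a_2$ are treated in the same way. At $x=0$ the objects with index $2$ are the complex conjugates of those with index $1$. Together with (12), this gives the last claim. ∎

### 6.3. The next term

**Lemma 8.** *Fix $\sigma\in H^0(K)$ and put $\tilde\beta=\det(\sigma\phi,\cdot)$, so that $\omega\tilde\beta=(0,\omega\sigma)\in Z$ and $\tilde\beta(\bar\phi)=(z-\bar z)\sigma$. There is a smooth section $\eta$, which depends on the potential only through $|\kappa|^2$, such that under the assumptions of Lemma 6*
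$$t^2\,b_1(0)(\omega\tilde\beta)=-\pi\sum_j\frac{e_\nu\,\big[\partial(\bar\kappa\tilde\beta)-\bar\kappa\eta\big](\bar\phi)}{|\omega_z|}(p_j)+O(t^{-1/2}).$$

*Proof.* We work at $x=0$. Put $w=(1+Y)^{-1}(0,\bar\phi)^t$, so that
$$b_1(0)=R_1\bar kw_2,\qquad w_1=-G_1\bar kw_2,\qquad w_2=\bar\phi+G_2kw_1 .$$
The section $w_2$ is bounded in $W^1$. Hence $\|w_1\|_{L^2}$ and $\|w_2-\bar\phi\|_{W^1}$ are both $O(\epsilon_\nu)$. By (9),
$$\partial w_2=kw_1-\iota_2R_2kw_1 .$$

Integrating by parts, and omitting $d^2z$, we obtain
$$t\,b_1(0)(\omega\tilde\beta)=\int\partial e_\nu\cdot\bar\kappa\tilde\beta(w_2)=-\int e_\nu\,\partial(\bar\kappa\tilde\beta)(w_2)-\int|\kappa|^2\tilde\beta(w_1)+O(\epsilon_\nu^2).$$
The error comes from the term $\iota_2R_2kw_1$. This is a smooth section of size $O(\epsilon_\nu)$, and it is integrated against $e_\nu$ times a fixed smooth section.

Define $\eta$ by the identity
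$$\int|\kappa|^2\tilde\beta(G_1f)=\int\eta(f)\qquad\text{for all }f .$$
It is smooth, because $G_1$ is bounded on Sobolev spaces of every order. Since $w_1=-G_1\bar kw_2$, we get
$$t\,b_1(0)(\omega\tilde\beta)=-\int e_\nu\big[\partial(\bar\kappa\tilde\beta)-\bar\kappa\eta\big](w_2)+O(\epsilon_\nu^2).$$
Replacing $w_2$ by $\bar\phi$ costs another $O(\epsilon_\nu^2)=O(t^{-3/2})$. Now apply (19). ∎
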